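\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbf{P}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ass}[thm]{Assumption}
\theoremstyle{remark}
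\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Deterministic equivalence for structured noise]
{Deterministic equivalence for structured noise and the Weyl law for random potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the logarithmic potential of a matrix under a small random
perturbation with independent entries, bounded normalized densities and an
arbitrary pattern of variances. Up to a small error it is the logarithm of an
operator capacity. Nothing is assumed about the small singular values of the
matrix. As an application we find, in every dimension, the limiting eigenvalue
distribution of non-selfadjoint elliptic difference operators on the torus under
a small random potential. It is given by a convex variational problem. It is the
Weyl law if and only if the Poisson bracket $\{\re p,\im p\}$ of the symbol has
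conditional mean zero given the position and the value of $p$.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

The eigenvalues of a large non-normal matrix are usually reached through
determinants. For an $n\times n$ matrix $X$, let $\mu_X$ be the empirical measure
of its eigenvalues, let $s_1(X)\geq\dots\geq s_n(X)$ be its singular values, and put
\[
 \cL_X(z)=\frac1n\log|\det(X-z)|,\qquad\text{so that}\qquad
 \mu_X=\frac1{2\pi}\Delta\cL_X .
\]
A vanishingly small random perturbation of $X$ may change $\cL_X$ by a quantity of
order one. A \emph{deterministic equivalent} is a non-random formula for the
outcome. Generalizing a result of Basak, Paquette and Zeitouni \cite{BPZ} on
Gaussian noise, Vogel and Zeitouni proved the following.

\begin{thm}[\cite{VZ}]\label{thm-VZ}
Let $A=A_n$ be deterministic, of polynomially bounded norm, and let $G=G_n$ be
random with $\E\|G\|=\mO(n^\kappa)$. Suppose that, for every deterministic $D$ of
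polynomially bounded norm, $s_n(D+G)\geq n^{-\mO(1)}$ with probability $1-o(1)$. Let
$n^{-\mO(1)}\leq\tau\leq1$ and $n^{-\mO(1)}\leq\delta=o(\tau n^{-\kappa})$. If $A$ has
$o(n/\log n)$ singular values in $[0,\tau]$, then
\[
 \frac1n\log|\det(A+\delta G)|-\frac1n\sum_{j:\,s_j(A)>\tau}\log s_j(A)
 \longrightarrow0\quad\text{in probability.}
\]
\end{thm}

Estimates of this kind lie behind the \emph{probabilistic Weyl law}: if $A$
quantizes a function $p$ on phase space, then the eigenvalues of $A+\delta G$ are
distributed like the values of $p$, see \cite{CZ,Vo,No}. They require a noise which
couples distant sites. For a \emph{random potential}, that is, for diagonal $G$,
both the hypothesis and the conclusion of Theorem \ref{thm-VZ} fail. A Jordan block,
for instance, stays triangular.

Hager \cite{Ha} and Sj\"ostrand \cite{Sj} proved that a small random potential does
lead to the Weyl law for operators whose symbol satisfies $p(x,-\xi)=p(x,\xi)$. Some
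restriction is needed, because the spectrum of $hD_x+g(x)$ on the circle lies on a
line for every $g$. More recently, Bertoni \cite{Be} obtained a Weyl law for
quantized tori with random potentials, and Giandinoto and Shapiro \cite{GS} studied
structured perturbations of tridiagonal matrices. This leaves three questions. What
replaces Theorem \ref{thm-VZ} when the noise has structure? For exactly which symbols
does a random potential produce the Weyl law? What is the limit for the other
symbols? We answer the first question for arbitrary matrices, and the other two for
elliptic difference operators.

We work with the following class of perturbations, in which $K\geq1$ is a fixed
constant.

\begin{ass}\label{ass-Q}
The $n\times n$ matrix $Q$ has the form $Q=\sum_{j=1}^m x_j\zeta_j^*$ with $m\leq Kn$,
where the $x_j\in\C^n$ are deterministic and the $\zeta_j\in\C^n$ are independent,
centered and square integrable. Moreover:
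\begin{enumerate}
\item \textbf{Size.} $\E\|Q\|_{\HS}^2\leq Kn$.
\item \textbf{Small ball bound.} For all $j$ and $b\in\C^n$, the variable
$\omega=\zeta_j^*b$ either vanishes almost surely or satisfies
\begin{equation}\label{eq-sb}
 \prob\big(|\omega-w|\leq t\,(\E|\omega|^2)^{1/2}\big)\leq Kt,\qquad w\in\C,\ t>0 .
\end{equation}
\end{enumerate}
\end{ass}

Our deterministic equivalent is
\begin{equation}\label{eq-cap}
 \cC(A,\delta)=\frac1{2n}\,\inf_{U>0}\,
 \log\frac{\det\big(A^*UA+\delta^2\,\E[Q^*UQ]\big)}{\det U},
\end{equation}
where $U$ runs over the positive definite $n\times n$ matrices. Thus $e^{2n\cC}$ is
the capacity, in the sense of Gurvits \cite{Gu1}, of the map
$U\mapsto\E[(A+\delta Q)^*U(A+\delta Q)]$. It depends on the noise only through its
covariance, and $\cC(A,\delta)\geq\frac1n\log|\det A|$.

\begin{thm}\label{thm-main}
There are $C,c>0$, depending only on $K$, with the following property. Let $Q$
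satisfy Assumption \ref{ass-Q}, let $\|A\|_{\HS}^2\leq Kn$, let $0<\delta\leq1/2$, and
let $B\geq1$ be such that $\cC(A,\delta)\geq-B$. Then, for $0<t\leq1$,
\[
 \Big|\frac1n\log|\det(A+\delta Q)|-\cC(A,\delta)\Big|
 \leq\frac{CB}{\sqrt{\log(1/\delta)}}+t
\]
with probability at least $1-2e^{-cnt^2}$.
\end{thm}

The lower bound on $\cC$ holds automatically on average over the spectral parameter.
For the eigenvalues we therefore need no hypothesis on small singular values, and
none on the speed at which the noise vanishes.

\begin{cor}\label{cor-esd}
Let $\|A_n\|_{\HS}^2\leq Kn$, let $Q_n$ satisfy Assumption \ref{ass-Q}, and let
$0<\delta_n\to0$. Then, almost surely,
\[
 \cL_{A_n+\delta_nQ_n}(z)-\cC(A_n-z,\delta_n)\longrightarrow0
 \quad\text{in }L^1_{\rm loc}(\C).
\]
In particular, $\mu_{A_n+\delta_nQ_n}-\frac1{2\pi}\Delta_z\cC(A_n-z,\delta_n)\to0$ in
the sense of distributions.
\end{cor}

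\begin{rem}\label{rem-noise}
(a) Let $Q=(\sigma_{jk}g_{jk})$, with arbitrary deterministic $\sigma_{jk}\geq0$ such
that $\sum\sigma_{jk}^2=\mO(n)$. Let the $g_{jk}$ be independent, real, centered, of
variance one, with densities bounded by $K_0$. Then Assumption \ref{ass-Q} holds, with
$\zeta_j^*$ the $j$th row. Indeed, a real linear combination of the $g_{jk}$ with a
unit vector of coefficients has density at most $\sqrt2K_0$ \cite[Theorem 1.2]{RV}, and
we apply this to $\re\omega$ or $\im\omega$. Complex entries with independent real and
imaginary parts of this kind are covered in the same way. So are Gaussian Toeplitz
matrices, which are sums of $2n$ independent terms of rank one.

(b) For i.i.d.\ noise, \eqref{eq-cap} reduces to a truncated sum of the
$\log s_j(A)$, as in Theorem \ref{thm-VZ}. The same happens for diagonal noise whenever
$A^T=A$, which is the matrix form of the symmetry in \cite{Ha,Sj}. See Proposition
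\ref{prop-sv}.

(c) In contrast with Theorem \ref{thm-VZ}, atoms cannot be allowed. Let $\delta=1/n$
and let $A+\delta Q$ be a cyclic shift with $\lfloor n/\log n\rfloor$ weights
$\delta\omega_j$, the other weights being $1$. For standard Gaussian $\omega_j$ the
eigenvalues have modulus $e^{-1}+o(1)$. For i.i.d.\ $\omega_j$ with an atom at $0$ they
all vanish, with probability $1-o(1)$.
\end{rem}

We turn to random potentials. Let $x\in\T^d=\R^d/\Z^d$ and $\xi\in\R^d/2\pi\Z^d$, and
let $dx$ and $d\xi$ be the uniform probability measures. Fix a finite set
$\cK\subset\Z^d$ containing $0$ and a symbol
\[
 p(x,\xi)=\sum_{k\in\cK}a_k(x)e^{ik\cdot\xi}.
\]

\begin{ass}\label{ass-p}
The coefficients $a_k:\T^d\to\C$ satisfy the following.
\begin{enumerate}
\item \textbf{Regularity.} They are H\"older continuous of some exponent
$\alpha\in(0,1]$.
\item \textbf{Ellipticity.} Let $\cK_0$ be the set of $k\neq0$ for which $a_k$ has no
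zero. Then $\cK_0$ generates the group $\Z^d$, and its convex hull contains $\cK$.
\end{enumerate}
\end{ass}

By a \emph{quantization} of $p$ we mean a sequence of matrices $P_N$, indexed by
$\Z_N^d=\Z^d/N\Z^d$, such that
\begin{equation}\label{eq-quant}
 P_N(y,y+k)=a_k(y/N)+\mO(N^{-\alpha}),\qquad y\in\Z_N^d,\ k\in\cK,
\end{equation}
and all other entries vanish. Define
\begin{equation}\label{eq-u}
 u_p(z)=\inf_{\varphi\in C^1(\T^d;\R)}
 \iint\log\big|p\big(x,\xi-i\nabla\varphi(x)\big)-z\big|\,dx\,d\xi .
\end{equation}

\begin{thm}\label{thm-shape}
Let $p$ satisfy Assumption \ref{ass-p} and let $P_N$ be a quantization of $p$. Let
$V_N$ be diagonal, with independent centered entries of variance one satisfying
\eqref{eq-sb}. Let $\delta_N\to0$ and $\log(1/\delta_N)=N^{o(1)}$. Then
$\nu_p=\frac1{2\pi}\Delta u_p$ is a compactly supported probability measure, and
\[
 \mu_{P_N+\delta_NV_N}\longrightarrow\nu_p\quad\text{weakly, almost surely.}
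\]
For each $z\in\C$ we also have $\cL_{P_N+\delta_NV_N}(z)\to u_p(z)$ almost surely.
\end{thm}

In particular, $\delta_N=N^{-\gamma}$ is allowed for every $\gamma>0$. The Weyl law is
the statement $\nu_p=p_*(dx\,d\xi)$. The next theorem replaces the symmetry hypothesis
by a necessary and sufficient condition. We write
$\{f,g\}=\partial_\xi f\cdot\partial_xg-\partial_xf\cdot\partial_\xi g$.

\begin{thm}\label{thm-weyl}
Let $p$ satisfy Assumption \ref{ass-p}, with $a_k\in C^1$. Then $\nu_p=p_*(dx\,d\xi)$
if and only if
\begin{equation}\label{eq-bracket}
 \int\{\re p,\im p\}(x,\xi)\,f\big(p(x,\xi)\big)\,d\xi=0
 \qquad\text{for all }x\in\T^d,\ f\in C(\C).
\end{equation}
\end{thm}

The same limit describes the quantizations of a typical fixed symbol, with no
$N$-dependent noise at all.

\begin{cor}\label{cor-fixed}
Let $p$ and $P_N$ be as in Theorem \ref{thm-shape}. Let
$q(x)=\sum_{j\in\Z^d}\sigma_jg_je^{2\pi ij\cdot x}$, where the $g_j$ are independent
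standard complex Gaussian variables, $\sigma_j>0$, $\sum|j|\sigma_j<\infty$ and
$\log(1/\sigma_j)\leq|j|^{o(1)}$ as $|j|\to\infty$. Then, almost surely, the empirical
eigenvalue measure of $P_N+\diag(q(y/N))$ converges weakly to $\nu_{p+q}$.
\end{cor}

The choice $\sigma_j=\exp(-\log^2(2+|j|))$ gives $q\in C^\infty$.

\begin{rem}\label{rem-ex}
(a) The Weyl law holds for the magnetic operators $p=\sum_j\cos(\xi_j-b_j(x))+W(x)$,
with $b_j$ real and $W$ complex, since the $\xi$-integral in \eqref{eq-u} is then an
even convex function of $\nabla\varphi$. It holds for the shear
$p=\cos\xi_1+\cos(\xi_2-ib(x_1))+W(x_1)$, because the bracket is odd and $p$ is even in
$\xi_1$. It fails for $p=2e^{i\xi}+e^{-i\xi}+W(x)$ whenever $W\in C^1$ is not constant:
here $p(x,\cdot)$ is injective, so \eqref{eq-bracket} would force the bracket to vanish.

(b) For $d=1$ the limit is explicit. Let $k_+=\max\cK$ and let
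$w_1(x,z),\dots,w_D(x,z)$ be the roots of $\sum a_k(x)w^k=z$, in order of decreasing
modulus. Then
\[
 u_p(z)=\max_{0\leq j\leq D}\int_0^1\gamma_j\,dx,\qquad
 \gamma_j=\log|a_{k_+}w_1\cdots w_j| .
\]
Indeed, by Jensen's formula the $\xi$-integral in \eqref{eq-u} is
$\max_j(\gamma_j+(k_+-j)\varphi')$, which gives ``$\geq$''. For a maximizing $j$ we have
$\int\log|w_{j+1}|\leq0\leq\int\log|w_j|$, where $|w_0|=\infty$ and $w_{D+1}=0$. So there
is a continuous $\varphi'$ of mean zero between $\log|w_{j+1}|$ and $\log|w_j|$, and it
gives equality.

(c) The proofs use the lattice. We do not treat differential operators in the
continuum.
\end{rem}

Several ideas come from elsewhere. Mai and Speicher \cite{MS} showed that capacity
computes the Fuglede--Kadison determinant of a matrix-valued semicircular element; see
\cite{Ka} for shifted elements. The link with scalar noise is made here by an inequality
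of Anari and Oveis Gharan \cite{AO} for stable polynomials, which descends from Gurvits'
proof of the van der Waerden bound \cite{Gu2}; see also \cite{SV}. The weight $\varphi$
in \eqref{eq-u} is an imaginary gauge in the sense of Hatano and Nelson \cite{HN}. Melin
and Sj\"ostrand \cite{MeSj} bounded determinants from above by integrals over complex
deformations of phase space, and studied the variation of these integrals. For constant
coefficients, minimization over constant imaginary momenta was proposed on physical
grounds in \cite{WSW}, and similar functionals govern dimer models \cite{KOS}. In both
Theorem \ref{thm-main} and Theorem \ref{thm-shape} the upper bound is easy, and the work
lies in the lower bound.

\section{Capacity and the second moment}\label{sec-cap}

In this section we bound the capacity in terms of
\[
 Z(\delta)=\E|\det(A+\delta Q)|^2 .
\]
Diagonalizing the covariance of $\zeta_j$, we write $\zeta_j^*=\sum_l\omega_{jl}y_{jl}^*$
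with deterministic $y_{jl}\neq0$ and centered orthonormal random variables $\omega_{jl}$.
We discard the $j$ with $x_j=0$, and we put $i=(j,l)$ and $x_i=x_j$. Then
\begin{equation}\label{eq-cov}
 Q=\sum_i\omega_ix_iy_i^*,\qquad \E[Q^*UQ]=\sum_i(x_i^*Ux_i)\,y_iy_i^* .
\end{equation}
The determinant is affine in each $\zeta_j^*$. Hence
\[
 \det\Big(A+\sum_iw_ix_iy_i^*\Big)=\sum_Sc_Sw^S,\qquad w^S=\prod_{i\in S}w_i,
\]
where $c_S=0$ if $S$ contains two indices with the same $j$. The remaining monomials
$\omega^S$ are orthonormal, so
\begin{equation}\label{eq-Z}
 Z(\delta)=\sum_S|c_S|^2\delta^{2|S|}.
\end{equation}

\begin{prop}\label{prop-cap}
For every $A$ and all $\delta,\varepsilon>0$,
\[
 \cC(A,\varepsilon\delta)\leq\frac1{2n}\log Z(\delta)+\frac{\varepsilon^2}2 .
\]
\end{prop}

\subsection{Stable polynomials}
A polynomial is \emph{stable} if it vanishes identically or has no zero with all its
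variables in the open upper half-plane. We use three standard facts, see \cite{Wa}.
\begin{itemize}
\item[(S1)] Giving a real value to a variable preserves stability.
\item[(S2)] If $a_{00}+a_{10}s+a_{01}t+a_{11}st$ is stable and has real coefficients,
then $a_{10}a_{01}\geq a_{00}a_{11}$.
\item[(S3)] (Lieb--Sokal \cite{LS}.) If $f_0+tf_1$ is stable, where $f_0,f_1$ do not
depend on $t$ and have degree at most one in the variable $s$, then $f_0-\partial_sf_1$
is stable.
\end{itemize}
The following lemma is due to Anari and Oveis Gharan \cite{AO}. We include its proof, in
the form that we need. We denote by $[s^St^S]g$ the coefficient of $s^St^S$ in $g$.

\begin{lem}\label{lem-AO}
Let $g(s,t)$, $s,t\in\C^M$, have non-negative coefficients and degree at most one in each
variable, and suppose that $g(s,-t)$ is stable. Then, for every $\theta\in[0,1]^M$,
\[
 \sum_S[s^St^S]g\;\geq\;\prod_i\theta_i^{\theta_i}(1-\theta_i)^{1-\theta_i}\cdot
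 \inf_{s,t>0}\frac{g(s,t)}{\prod_i(s_it_i)^{\theta_i}} .
\]
\end{lem}

\begin{proof}
Write $g=a+bs_M+ct_M+ds_Mt_M$, where $a,b,c,d$ are polynomials in the other variables. By
(S3), followed by (S1) at $s_M=0$, the polynomial $a+d$ satisfies the hypotheses of the
lemma with $M-1$ in place of $M$. The left-hand side is the same for $a+d$ as for $g$.

Give positive values to the other variables. By (S1) and (S2), $bc\leq ad$. Hence, for
$v>0$,
\[
 \inf_{s_Mt_M=v}g=a+2\sqrt{bcv}+dv\leq(\sqrt a+\sqrt{dv})^2\leq(a+d)(1+v).
\]
Since $\inf_{v>0}(1+v)v^{-\theta_M}=\theta_M^{-\theta_M}(1-\theta_M)^{\theta_M-1}$, we get
\[
 a+d\geq\theta_M^{\theta_M}(1-\theta_M)^{1-\theta_M}
 \inf_{s_M,t_M>0}g\,(s_Mt_M)^{-\theta_M}.
\]
The lemma follows by induction on $M$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-cap}}
Only \eqref{eq-cov} and \eqref{eq-Z} will be used, so we may absorb $\delta$ in the $x_i$
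and take $\delta=1$. For $\tau\geq0$ put
\[
 \Sigma=\tau+\sum_is_ix_ix_i^*,\qquad \Theta=\tau+\sum_it_iy_iy_i^*,\qquad
 g_\tau(s,t)=\det\begin{pmatrix}\Sigma&A\\-A^*&\Theta\end{pmatrix}.
\]
Let $H$ be this block matrix at $s=t=0$. Let $X_S$ and $Y_T$ be the matrices with columns
$(x_i)_{i\in S}$ and $(y_i)_{i\in T}$. The polynomial $g_\tau$ has degree at most one in
each variable, and if $H$ is invertible, then
\begin{equation}\label{eq-coef}
 [s^St^T]g_\tau=\det H\cdot\det\big((X_S\oplus Y_T)^*H^{-1}(X_S\oplus Y_T)\big).
\end{equation}
For $\tau=0$ and invertible $A$ this gives
$[s^St^S]g_0=|\det A\,\det(Y_S^*A^{-1}X_S)|^2=|c_S|^2$. By continuity,
$[s^St^S]g_0=|c_S|^2$ for every $A$. Therefore
\begin{equation}\label{eq-Ztau}
 Z_\tau:=\sum_S[s^St^S]g_\tau\longrightarrow Z(1),\qquad\tau\to0 .
\end{equation}

Fix $\tau>0$. We check that Lemma \ref{lem-AO} applies to $g=g_\tau$. Both matrices in
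\eqref{eq-coef} have the form
$\left(\begin{smallmatrix}D_1&E\\-E^*&D_2\end{smallmatrix}\right)$ with $D_1,D_2\geq0$.
Such a matrix has determinant $\det D_1\det(D_2+E^*D_1^{-1}E)\geq0$ if $D_1>0$, and hence
non-negative determinant in general. So the coefficients of $g$ are non-negative. Next,
changing the sign of the second block row gives
\[
 g(s,-t)=\pm\det\Big(H'+\sum_is_i\Pi_i+\sum_it_i\Pi_i'\Big),
\]
with $H'$ Hermitian and invertible and $\Pi_i,\Pi_i'\geq0$. Suppose that all $s_i,t_i$ lie
in the upper half-plane and that $v$ is a null vector of this matrix. The imaginary part
of the quadratic form shows that $\Pi_iv=\Pi_i'v=0$ for all $i$. Then $H'v=0$, so $v=0$.
Thus $g(s,-t)$ is stable.

For $s,t\geq0$ put
\[
 U=(\Sigma+A\Theta^{-1}A^*)^{-1},\qquad W=(\Theta+A^*\Sigma^{-1}A)^{-1}.
\]
By Schur's formula $g=\det\Theta/\det U=\det\Sigma/\det W$, whence
$\partial_{s_i}\log g=x_i^*Ux_i$ and $\partial_{t_i}\log g=y_i^*Wy_i$. Since
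$0<U,W\leq\tau^{-1}$, Brouwer's theorem provides $s,t>0$ such that
\begin{equation}\label{eq-dyson}
 t_i=x_i^*Ux_i,\qquad s_i=y_i^*Wy_i\qquad\text{for all }i .
\end{equation}
From now on everything is evaluated at this point. The numbers
\[
 \theta_i=s_it_i=s_i\partial_{s_i}\log g=t_i\partial_{t_i}\log g
\]
lie in $[0,1]$. The function $\log g$ is convex in $(\log s,\log t)$, so for this $\theta$
the infimum in Lemma \ref{lem-AO} is attained at our point. We have
$(1-\theta_i)^{1-\theta_i}\geq e^{-\theta_i}$ and
$\sum\theta_i=\tr(U(\Sigma-\tau))\leq\tr(U\Sigma)$. Consequently,
\begin{equation}\label{eq-lowZ}
 Z_\tau\geq g\,e^{-\tr(U\Sigma)} .
\end{equation}

We now use $U$ as a test matrix in \eqref{eq-cap}. By \eqref{eq-cov} and \eqref{eq-dyson},
$\E[Q^*UQ]=\Theta-\tau\leq\Theta$. Moreover, $\tr(\Theta^{-1}A^*UA)=n-\tr(U\Sigma)$. Since
$\det D\leq e^{\tr D-n}$ for $D\geq0$, we obtain
\[
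 e^{2n\cC(A,\varepsilon)}
 \leq g\,\det\big(\Theta^{-1/2}A^*UA\Theta^{-1/2}+\varepsilon^2\big)
 \leq g\,e^{n\varepsilon^2-\tr(U\Sigma)}\leq e^{n\varepsilon^2}Z_\tau ,
\]
where the last step is \eqref{eq-lowZ}. In view of \eqref{eq-Ztau}, the proposition
follows. \qed

\section{The random determinant}\label{sec-rand}

In this section the constants depend only on $K$, unless indicated otherwise. For a random
variable $F$ and $r>0$ we write $\|F\|_r=(\E|F|^r)^{1/r}$.

\subsection{Moment estimates}

\begin{lem}\label{lem-one}
There are $C>0$ and $\rho\in(0,1)$ such that the following holds. Let $\omega$ be centered,
with $\E|\omega|^2=1$, and let it satisfy \eqref{eq-sb}. Then, for all $a\in\C$,
\begin{align}
 \E\log|a+\omega|&\geq\tfrac12\log(|a|^2+1)-C,\label{eq-one1}\\
 \E|a+\omega|^r&\leq\exp\big(r\,\E\log|a+\omega|+Cr^2\big),
 \qquad-\tfrac14\leq r\leq2,\label{eq-one2}\\
 \|a+\omega\|_{3/2}^2&\geq|a|^2+\rho^2.\label{eq-one3}
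\end{align}
\end{lem}

\begin{proof}
Let $Y=|a+\omega|(|a|^2+1)^{-1/2}$, so that $\E Y^2=1$, and let $t\leq1/4$. If $|a|\leq2$,
then $\prob(Y\leq t)\leq Ct$. If $|a|>2$, then \eqref{eq-sb} and Chebyshev's inequality give
\[
 \prob(Y\leq t)\leq\min(2Kt|a|,\,4|a|^{-2})\leq Ct^{2/3}.
\]
Hence $\E e^{|\log Y|/2}\leq C$. This proves \eqref{eq-one1}. It also proves
\eqref{eq-one2} for $|r|\leq1/4$, by expanding $e^{r(\log Y-\E\log Y)}$ to second order. For
$1/4\leq r\leq2$, \eqref{eq-one2} follows from $\E Y^r\leq1$ and \eqref{eq-one1}.

The Hessian of $w\mapsto|w|^{3/2}$ is at least $\frac34|w|^{-1/2}$. As $\E\omega=0$ and
$\prob(|\omega|\geq1/(2K))\geq1/2$, Taylor's formula gives
\[
 \E|a+\omega|^{3/2}\geq|a|^{3/2}+\tfrac38\,\E\frac{|\omega|^2}{(|a|+|\omega|)^{1/2}}
 \geq|a|^{3/2}+\frac{c}{(1+|a|)^{1/2}} .
\]
On the other hand,
$(|a|^2+\rho^2)^{3/4}\leq|a|^{3/2}+\min(\rho^{3/2},\rho^2|a|^{-1/2})$. So \eqref{eq-one3}
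holds for small $\rho$.
\end{proof}

\begin{lem}\label{lem-many}
Let $A$ be any matrix, let $\delta>0$ and $F=\det(A+\delta Q)$, and suppose that
$Z(\delta)>0$. Then $\log|F|$ is integrable, and
\begin{align}
 \E|F|^r&\leq\exp\big(r\,\E\log|F|+Cr^2n\big),\qquad-\tfrac14\leq r\leq2,\label{eq-mgf}\\
 \|F\|_{3/2}^2&\geq Z(\rho\delta).\label{eq-hyper}
\end{align}
\end{lem}

\begin{proof}
Let $\E_j$ denote integration in $\zeta_j$ alone. When the other vectors are fixed,
$F=a+\zeta_j^*b$. Either the second term vanishes almost surely, or Lemma \ref{lem-one}
applies after rescaling.

Write $F=F_0+\sum_{l\geq1}F_l\,\omega_{ml}$. By \eqref{eq-one1},
$\E_m\log|F|\geq\max_{l\geq0}\log|F_l|-C$. One of the $F_l$ is a non-zero polynomial of the
same kind in $\zeta_1,\dots,\zeta_{m-1}$. By induction, $\E\log|F|>-\infty$.

The martingale differences of $\log|F|$ are
\[
 d_j=\E_{j+1}\cdots\E_m\big(\log|F|-\E_j\log|F|\big).
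\]
Jensen's inequality and \eqref{eq-one2} give $\E_je^{rd_j}\leq e^{Cr^2}$. Since $m\leq Kn$,
\eqref{eq-mgf} follows.

Finally, let $(\zeta_j')$ be an independent copy of $(\zeta_j)$, with expectation $\E'$,
and put
\[
 G_j=\E'|F(\zeta_1,\dots,\zeta_j,\rho\zeta'_{j+1},\dots,\rho\zeta'_m)|^2 .
\]
The reverse Minkowski inequality in $L^{3/4}(\zeta_j)$ and \eqref{eq-one3} give
$(\E_jG_j^{3/4})^{4/3}\geq G_{j-1}$. Hence $\E G_m^{3/4}\geq G_0^{3/4}$, which is
\eqref{eq-hyper}.
\end{proof}

\subsection{Proof of Theorem \ref{thm-main} and Corollary \ref{cor-esd}}
Let $X=A+\delta Q$. For $U>0$, concavity of $\log\det$ gives
$\E\log\det(X^*UX)\leq\log\det\E[X^*UX]$. Therefore, for every $\delta>0$,
\begin{equation}\label{eq-jensen}
 \frac1n\E\log|\det(A+\delta Q)|\leq\cC(A,\delta).
\end{equation}

Put $\lambda=\log(1/\delta)$ and $h(s)=\frac1{2n}\log Z(e^s)$. Proposition \ref{prop-cap}
with $\varepsilon=1$ gives $h(-\lambda)\geq-B-\frac12$. So, by \eqref{eq-Z}, $h$ is finite,
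convex and non-decreasing. By \eqref{eq-mgf} with $r=2$, by \eqref{eq-jensen}, and by the
choice $U=1$ in \eqref{eq-cap},
\[
 h(0)\leq\cC(A,1)+C\leq\tfrac12\log(2K)+C .
\]
Thus $h(0)-h(-\lambda/2)\leq CB$, and convexity shows that
\begin{equation}\label{eq-slope}
 h\ \text{has Lipschitz constant at most }CB/\lambda\text{ on }(-\infty,-\lambda/2].
\end{equation}
We apply Proposition \ref{prop-cap} again, with $\varepsilon=(1+\lambda)^{-1/2}$ and with
$\delta/\varepsilon$ in place of $\delta$. Together with \eqref{eq-slope} this gives
\begin{equation}\label{eq-Ch}
 \cC(A,\delta)\leq h(-\lambda)+CB\,\frac{\log(1+\lambda)}{\lambda}+\frac1{2(1+\lambda)}.
\end{equation}

It remains to compare $h(-\lambda)=\frac1n\log\|F\|_2$ with $\frac1n\E\log|F|$, where
$F=\det(A+\delta Q)$. For $0<r\leq1$, H\"older's inequality gives
$\|F\|_{3/2}\leq\|F\|_r^\vartheta\|F\|_2^{1-\vartheta}$ with
$\vartheta=r/(6-3r)\geq r/6$. Hence, by \eqref{eq-hyper} and \eqref{eq-slope},
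\[
 \log\frac{\|F\|_2}{\|F\|_r}\leq\frac6r\log\frac{\|F\|_2}{\|F\|_{3/2}}
 \leq\frac{6n}r\big(h(-\lambda)-h(-\lambda+\log\rho)\big)\leq\frac{CBn}{r\lambda}.
\]
By \eqref{eq-mgf}, $\log\|F\|_r\leq\E\log|F|+Crn$. We choose $r=\min(1,\lambda^{-1/2})$ and
combine these bounds with \eqref{eq-jensen} and \eqref{eq-Ch}. The result is
\begin{equation}\label{eq-mean}
 0\leq\cC(A,\delta)-\frac1n\E\log|F|\leq\frac{CB}{\sqrt\lambda}.
\end{equation}
Markov's inequality and \eqref{eq-mgf}, with $r$ a small multiple of $\pm t$, show that
$\log|F|$ deviates from its mean by more than $tn$ with probability at most $2e^{-cnt^2}$.
This proves Theorem \ref{thm-main}.

For Corollary \ref{cor-esd}, fix a disc $D$ and write $\cL_n=\cL_{A_n+\delta_nQ_n}$. We have
\begin{equation}\label{eq-sand}
 -B_n(z)\leq\cC(A_n-z,\delta_n)\leq C_D,\qquad B_n=1+\max(0,-\cL_{A_n}),\quad z\in D .
\end{equation}
The $B_n$ are bounded in $L^2(D)$, because $\max(0,-\log|z|)$ belongs to $L^2(\C)$. So
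\eqref{eq-mean} shows that $\cC(A_n-z,\delta_n)-\E\cL_n(z)\to0$ in $L^1(D)$. Next,
\eqref{eq-mgf} with $r=\pm\frac14n^{-1/2}$ gives
\begin{equation}\label{eq-four}
 \E\int_D|\cL_n-\E\cL_n|^4\leq C_D\,n^{-2},
\end{equation}
with a constant that does not depend on $A_n$. This bound is summable, and the corollary
follows. \qed

\subsection{Lower bounds by minors}
To evaluate the capacity we use the next lemma. Here $A_{I,J}$ is the submatrix with rows
$I$ and columns $J$, and an empty determinant equals $1$.

\begin{lem}\label{lem-minor}
Let $U>0$, let $\Theta\geq0$ be diagonal, and let $|I|=|J|$. Then
\[
 \frac{\det(A^*UA+\Theta)}{\det U}\geq|\det A_{I,J}|^2\,
 \frac{\prod_{j\notin J}\Theta_{jj}}{\prod_{i\notin I}U_{ii}} .
\]
\end{lem}

\begin{proof}
Expanding in the entries of $\Theta$ gives a sum of non-negative terms, so the numerator is
at least $\det((A^*UA)_{J,J})\prod_{j\notin J}\Theta_{jj}$. Let $U'$ be the Schur complement
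of $U_{I^c,I^c}$ in $U$. Then $U\geq U'\oplus0$, so
$(A^*UA)_{J,J}\geq (A_{I,J})^*U'A_{I,J}$. By Hadamard's inequality,
$\det U'\geq\det U/\prod_{i\notin I}U_{ii}$.
\end{proof}

Suppose that $Q$ is diagonal, with independent entries of variance one. Then $\E[Q^*UQ]$ is
the diagonal part of $U$. Write $U_{yy}=e^{-2\phi(y)}$ and $\phi(I)=\sum_{y\in I}\phi(y)$.
The lemma gives
\begin{equation}\label{eq-Phi}
 n\,\cC(A,\delta)\geq\inf_\phi\Phi(\phi),\qquad
 \Phi(\phi)=\max_{|I|=|J|}\Big(\log|\det A_{I,J}|+\phi(J)-\phi(I)-\lambda(n-|J|)\Big),
\end{equation}
where still $\lambda=\log(1/\delta)$. We also recall that, by the Cauchy--Binet formula,
\begin{equation}\label{eq-CB}
 \max_{|I|=|J|=\nu}|\det A_{I,J}|\geq\binom n\nu^{-1}\prod_{j\leq\nu}s_j(A).
\end{equation}

\begin{prop}\label{prop-sv}
Let $\|A\|_{\HS}^2\leq Kn$, $0<\delta\leq1/2$ and $B\geq1$, and suppose that
\[
 \mathcal S=\frac1n\sum_j\log\max(s_j(A),\delta)\geq-B .
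\]
Assume either that $Q$ has independent entries of variance $1/n$, or that $A^T=A$ and $Q$ is
diagonal with independent entries of variance one. Then
$|\cC(A,\delta)-\mathcal S|\leq CB/\sqrt\lambda$.
\end{prop}

\begin{proof}
The positive terms of $n\mathcal S$ add up to at most $Cn$. So at most $CBn/\lambda$ singular
values lie below $\sqrt\delta$, and the choice $U=1$ gives
$\cC\leq\mathcal S+CB/\lambda+\delta$. Let $k$ be the number of singular values below
$\delta$, and take $I,J$ maximizing \eqref{eq-CB} with $\nu=n-k$. In the first case we
normalize $\tr U=n$, so that $\E[Q^*UQ]=1$ and
$\prod_{i\notin I}U_{ii}\leq(n/k)^k\leq\binom nk$, and we apply Lemma \ref{lem-minor}. In the
second case we apply \eqref{eq-Phi}; exchanging $I$ and $J$ if necessary, we have
$\phi(J)\geq\phi(I)$. In both cases
$\cC\geq\mathcal S-\frac2n\log\binom nk\geq\mathcal S-4\sqrt{k/n}$.
\end{proof}

\section{Difference operators}\label{sec-diff}

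The aim of this section is the following deterministic statement. The capacity is the one
associated with diagonal noise of variance one.

\begin{prop}\label{prop-limit}
Let $p$, $P_N$ and $\delta_N$ be as in Theorem \ref{thm-shape}. Then
$\cC(P_N-z,\delta_N)\to u_p(z)$ for every $z\in\C$.
\end{prop}

We write $A=P_N-z$, $n=N^d$, $\lambda=\log(1/\delta_N)$ and $r=\max_{k\in\cK}|k|_\infty$.
Distances in $\Z_N^d$ are taken in the maximum norm. Constants may now depend on $p$, on the
constant in \eqref{eq-quant}, and on an upper bound for $|z|$.

\subsection{Constant coefficients}
For $\eta\in\R^d$ put
\[
 R_z(x,\eta)=\int\log|p(x,\xi-i\eta)-z|\,d\xi,\qquad
 \mathcal J_z(\varphi)=\int R_z(x,\nabla\varphi(x))\,dx,
\]
so that $u_p(z)=\inf\mathcal J_z$. The function $R_z(x,\cdot)$ is known as the Ronkin
function. It is convex, being a plurisubharmonic function which depends only on the
imaginary part of its argument. Let
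\[
 \kappa(\eta)=\max_{k\in\cK}e^{k\cdot\eta}\geq1,\qquad
 f_{x,\eta}(\xi)=\frac{p(x,\xi-i\eta)-z}{\kappa(\eta)} .
\]
By ellipticity, the maximum defining $\kappa(\eta)$ is attained in $\cK_0$. Hence all the
$f_{x,\eta}$ belong to a compact set of the form
\[
 \cF=\Big\{f=\sum_{k\in\cK}f_ke^{ik\cdot\xi}:\ c\leq\max|f_k|\leq C\Big\}.
\]
There is $\beta\in(0,1]$ such that
\begin{equation}\label{eq-sub}
 \big|\{\xi:|f(\xi)|\leq t\}\big|\leq Ct^{2\beta},\qquad f\in\cF,\ t>0 .
\end{equation}
For $d=1$ this follows by factoring $f$. For larger $d$, view $f$ as a Laurent polynomial in
$e^{i\xi_d}$. By induction, one of its coefficients has modulus at least $t^{1/2}$ outside a
set whose measure is bounded by a power of $t$. Outside that set we use the case $d=1$.

By \eqref{eq-sub}, $\fm(f)=\int\log|f|\,d\xi$ is the uniform limit on $\cF$ of
$\int\log\max(|f|,t)\,d\xi$ as $t\to0$. So $\fm$ is bounded and uniformly continuous on
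$\cF$. We have
\begin{equation}\label{eq-R}
 R_z(x,\eta)=\log\kappa(\eta)+\fm(f_{x,\eta}).
\end{equation}
It follows that $R_z$ is uniformly continuous in $x$, uniformly in $\eta$, and that
$-C\leq R_z\leq C(1+|\eta|)$. By convexity, $R_z$ is then $C$-Lipschitz in $\eta$. In
particular $u_p(z)$ is finite, and by mollification the infimum in \eqref{eq-u} is unchanged
if we allow Lipschitz $\varphi$.

If $|z|>\sup|p|$, Cauchy's theorem applied to $\log(1-p/z)$ shows that $R_z(x,\cdot)$ is
constant in a neighborhood of $0$ which does not depend on $x$. By convexity,
\begin{equation}\label{eq-large}
 u_p(z)=\mathcal J_z(0),\qquad|z|>\sup|p| .
\end{equation}

Next we find a large and well-conditioned minor in a box. Let
$\Lambda=\{0,\dots,\ell-1\}^d$ and $T(f)=(f_{b'-b})_{b,b'\in\Lambda}$, where $f_k=0$ for
$k\notin\cK$.

\begin{lem}\label{lem-box}
For large $\ell$ and every $f\in\cF$ there are $I,J\subset\Lambda$ such that
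\[
 |I|=|J|\geq\ell^d-C\ell^{d-\beta},\qquad
 \log|\det T(f)_{I,J}|\geq\ell^d(\fm(f)-o(1)),\qquad
 \|(T(f)_{I,J})^{-1}\|\leq\ell^{2d+1}.
\]
Here $o(1)$ tends to zero as $\ell\to\infty$, uniformly in $f$.
\end{lem}

\begin{proof}
The matrix $T=T(f)$ differs in at most $\nu_1=\mO(\ell^{d-1})$ rows from the circulant
matrix whose singular values are $|f(2\pi b/\ell)|$, $b\in\Lambda$. Put $\tau=\ell^{-1/2}$.
Since $f$ is $C$-Lipschitz, \eqref{eq-sub} shows that the number $\nu_0$ of these values
which are at least $\tau$ satisfies $\nu_0\geq\ell^d-C\ell^{d-\beta}$. Since
$\log\max(|f|,\tau)$ is $C\ell^{1/2}$-Lipschitz and $\tau\leq1$, the sum of the logarithms of
these $\nu_0$ values is at least $\ell^d(\fm(f)-C\ell^{-1/2})$. Let $\nu=\nu_0-\nu_1$. By
interlacing, and because $|f|\leq C$,
\[
 s_\nu(T)\geq\tau,\qquad\sum_{j\leq\nu}\log s_j(T)\geq\ell^d(\fm(f)-o(1)).
\]
Let $M_j$ be the largest modulus of a $j\times j$ minor of $T$, and let $I,J$ realize
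$M_\nu$. The first two claims follow from \eqref{eq-CB}, since
$\log\binom{\ell^d}{\nu}=o(\ell^d)$.

The Schur complement of a submatrix realizing $M_{\nu-1}$ has entries of modulus at most
$M_\nu/M_{\nu-1}$. So $T$ is within $\ell^dM_\nu/M_{\nu-1}$ of a matrix of rank $\nu-1$, and
$\tau\leq\ell^dM_\nu/M_{\nu-1}$. By Cramer's rule, the entries of $(T_{I,J})^{-1}$ have
modulus at most $M_{\nu-1}/M_\nu\leq\ell^d/\tau$. This gives the third claim.
\end{proof}

\subsection{Upper bound}
Let $\varphi\in C^1$ and $\phi(y)=N\varphi(y/N)$. The choice $U=\diag(e^{-2\phi})$ in
\eqref{eq-cap} gives
\[
 \cC(A,\delta_N)\leq\frac1{2n}\log\det(\widetilde A^*\widetilde A+\delta_N^2),\qquad
 \widetilde A=e^{-\phi}Ae^{\phi}.
\]
Up to a uniform $o(1)$, the entries $\widetilde A(y,y+k)$ are the Fourier coefficients at
$x=y/N$ of $\widetilde p(x,\xi)=p(x,\xi-i\nabla\varphi(x))-z$. Expanding the trace, we find
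$\frac1n\tr(\widetilde A^*\widetilde A)^j\to\iint|\widetilde p|^{2j}$ for every $j$. The norms
$\|\widetilde A\|$ are bounded. Hence, for every $\varepsilon>0$,
\[
 \limsup_{N\to\infty}\cC(A,\delta_N)\leq
 \frac12\iint\log(|\widetilde p|^2+\varepsilon^2)\,dx\,d\xi .
\]
Letting $\varepsilon\to0$ and minimizing over $\varphi$, we get
$\limsup\cC(A,\delta_N)\leq u_p(z)$.

\subsection{Lower bound}
By \eqref{eq-Phi} it suffices to prove that
\begin{equation}\label{eq-goal}
 \Phi(\phi)\geq n(u_p(z)-o(1)),\qquad\text{uniformly in }\phi:\Z_N^d\to\R .
\end{equation}
The difficulty is that $\phi$ is arbitrary. We choose the minor in \eqref{eq-Phi} at random,
so that on average it sees only a mollification of $\phi$. We may assume that
$\Phi(\phi)\leq nu_p(z)$. Below, $\langle\cdot\rangle$ is the average over $\Z_N^d$, and
$\nabla\phi$ is the vector of forward differences.

\smallskip
\emph{Step 1: a gradient bound.}
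Partition $\Z_N^d$ into boundedly many classes, in each of which distinct points are at
distance more than $2r$. Let $k\in\cK_0$, and let $I$ be the set of $y$ in a given class with
$\phi(y+k)>\phi(y)$. Then $A_{I,I+k}$ is a diagonal matrix whose diagonal entries have modulus
at least $c$. So \eqref{eq-Phi} gives $\phi(I+k)-\phi(I)\leq Cn\lambda$. We sum over the classes
and use $\langle\phi(\cdot+k)-\phi\rangle=0$ to get
$\langle|\phi(\cdot+k)-\phi|\rangle\leq C\lambda$. Since $\cK_0$ generates $\Z^d$,
\begin{equation}\label{eq-grad}
 \langle|\nabla\phi|\rangle\leq C\lambda .
\end{equation}

\smallskip
\emph{Step 2: mollification.}
Set
\[
 \ell=\lceil\lambda^{2/\beta}\rceil,\qquad\ell_1=\ell+r,\qquad L=\ell^2\ell_1,\qquad
 \Gamma=\{0,\dots,L-1\}^d .
\]
Then $\ell\to\infty$, $\lambda\ell^{-\beta}\to0$ and $L=N^{o(1)}$. Define
\[
 \bar\phi(w)=L^{-d}\sum_{y\in w+\Gamma}\phi(y),\qquad\eta(w)=\nabla\bar\phi(w).
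\]
For a coordinate vector $e$, the difference $\eta(w+e)-\eta(w)$ involves $\nabla\phi$ only on
two faces of the cube. Hence \eqref{eq-grad} gives
\begin{equation}\label{eq-eta}
 \langle|\eta|\rangle\leq C\lambda,\qquad\langle|\eta(\cdot+e)-\eta|\rangle\leq C\lambda/L .
\end{equation}
Put $E(w)=\sum_{b\in\Lambda}|\bar\phi(w+b)-\bar\phi(w)-\eta(w)\cdot b|$. Summing along lattice
paths of length at most $d\ell$, we deduce that
\begin{equation}\label{eq-E}
 \ell^{-d}\langle E\rangle\leq C\ell^2\lambda/L=o(1).
\end{equation}

\smallskip
\emph{Step 3: one box.}
For $w\in\Z_N^d$, let $I_w,J_w$ be given by Lemma \ref{lem-box} for $f=f_{w/N,\eta(w)}$, and let
$v_w=\sum_{b\in J_w}b-\sum_{b\in I_w}b$. Let $y\in w+\Gamma$. By \eqref{eq-quant} and H\"older
continuity, the matrix
\[
 \Big(\kappa(\eta(w))^{-1}e^{\eta(w)\cdot(b'-b)}A(y+b,y+b')\Big)_{b,b'\in\Lambda}
\]
differs from $T(f)$ by $\mO((L/N)^\alpha)$ in norm, whatever the size of $\eta(w)$. Since
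$\ell^{2d+1}(L/N)^\alpha\to0$, the logarithms of the moduli of their $(I_w,J_w)$ minors differ by
$o(\ell^d)$. Using \eqref{eq-R} and $0\leq\log\kappa(\eta)\leq C|\eta|$, we obtain
\begin{equation}\label{eq-onebox}
 \log|\det A_{y+I_w,\,y+J_w}|+\eta(w)\cdot v_w
 \geq\ell^d\Big(R_z\big(\tfrac wN,\eta(w)\big)-o(1)-C\ell^{-\beta}|\eta(w)|\Big).
\end{equation}

\smallskip
\emph{Step 4: a random tiling.}
Choose $w_0\in\Z_N^d$ and $\sigma\in\{0,\dots,\ell_1-1\}^d$ uniformly and independently. With
$M=\lfloor N/(L+\ell_1)\rfloor$, put
\[
 \mathcal W=w_0+(L+\ell_1)\{0,\dots,M-1\}^d,\qquad
 \mathcal Y_w=w+\sigma+\ell_1\{0,\dots,\ell^2-1\}^d\subset w+\Gamma .
\]
The boxes $y+\Lambda$, for $w\in\mathcal W$ and $y\in\mathcal Y_w$, are at distance more than $r$
from each other. Together they contain $n'=M^d\ell^{3d}=n(1-\mO(1/\ell))$ points. Let $I$ be the
union of the sets $y+I_w$, and $J$ the union of the sets $y+J_w$. Then $A_{I,J}$ is block
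diagonal, and $n-|J|\leq Cn\ell^{-\beta}$.

As $\sigma$ varies, the sets $\mathcal Y_w$ partition $w+\Gamma$. So the mean over $\sigma$ of
$\sum_{y\in\mathcal Y_w}\phi(y+b)$ is $\ell^{2d}\bar\phi(w+b)$. Since $|I_w|=|J_w|$, it follows that
\[
 \E_\sigma\big[\phi(J)-\phi(I)\big]\geq
 \ell^{2d}\sum_{w\in\mathcal W}\big(\eta(w)\cdot v_w-2E(w)\big).
\]
We insert $I,J$ in \eqref{eq-Phi}, apply \eqref{eq-onebox} to every box, and average over $\sigma$
and $w_0$. The terms $\eta(w)\cdot v_w$ cancel, and we are left with
\[
 \Phi(\phi)\geq n'\Big(\big\langle R_z(\tfrac\cdot N,\eta)\big\rangle-o(1)
 -C\ell^{-\beta}\langle|\eta|\rangle-2\ell^{-d}\langle E\rangle\Big)-Cn\lambda\ell^{-\beta}.
\]
By \eqref{eq-eta} and \eqref{eq-E}, this means that
\begin{equation}\label{eq-disc}
 \Phi(\phi)\geq n'\big\langle R_z(\tfrac\cdot N,\eta)\big\rangle-o(n).
\end{equation}

\smallskip
\emph{Step 5: return to the torus.}
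Extend $\bar\phi$ to each unit cube by multilinear interpolation, and put
$\varphi(x)=N^{-1}\bar\phi(Nx)$. This is a Lipschitz function on $\T^d$. For $Nx\in w+(0,1)^d$,
each component of $\nabla\varphi(x)$ is a convex combination of the corresponding components of
$\eta(w+b)$, $b\in\{0,1\}^d$. By \eqref{eq-eta} and the continuity properties of $R_z$ noted after
\eqref{eq-R},
\[
 \big\langle R_z(\tfrac\cdot N,\eta)\big\rangle\geq\mathcal J_z(\varphi)-o(1)-C\lambda/L
 \geq u_p(z)-o(1).
\]
Together with \eqref{eq-disc}, this proves \eqref{eq-goal}, and hence Proposition
\ref{prop-limit}. \qed

\subsection{Proof of Theorem \ref{thm-shape} and Corollary \ref{cor-fixed}}
The matrix $V_N$ satisfies Assumption \ref{ass-Q}. The convergence at a fixed $z$ follows from
Theorem \ref{thm-main}, Proposition \ref{prop-limit} and the Borel--Cantelli lemma. By
\eqref{eq-sand}, the functions $\cC(P_N-z,\delta_N)$ are bounded in $L^2_{\rm loc}$, so they also
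converge to $u_p$ in $L^1_{\rm loc}$. By Corollary \ref{cor-esd}, almost surely,
$\cL_{P_N+\delta_NV_N}\to u_p$ in $L^1_{\rm loc}$. Thus $\nu_p$ is a positive measure and
$\mu_{P_N+\delta_NV_N}\to\nu_p$ vaguely. By \eqref{eq-large}, $u_p$ agrees near infinity with the
logarithmic potential of $p_*(dx\,d\xi)$. So $\nu_p$ has compact support and mass one, and the
convergence is weak. This proves Theorem \ref{thm-shape}.

For Corollary \ref{cor-fixed}, note that almost surely $q\in C^1$, so that $p+q$ satisfies
Assumption \ref{ass-p}. Put
\[
 \delta_N=\min\Big(N^{-2},\min_{|j|_\infty\leq N}\sigma_j\Big).
\]
Then $\log(1/\delta_N)=N^{o(1)}$. The covariance of the Gaussian vector $(q(y/N))_y$ is a circulant
matrix with eigenvalues $n\sum_{j'\equiv j\,(N)}\sigma_{j'}^2\geq\delta_N^2$. On an enlarged
probability space we can therefore write
\[
 P_N+\diag(q(y/N))=A_N+\delta_NV_N,
\]
where $V_N$ is diagonal, has independent standard complex Gaussian entries, and is independent of
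$A_N$. Almost surely $\|\delta_NV_N\|\leq1/N$ for large $N$. Then $A_N$ is a quantization of $p+q$,
and $\cC(A_N-z,\delta_N)\to u_{p+q}(z)$ by Proposition \ref{prop-limit}. We apply \eqref{eq-mean} and
\eqref{eq-four} conditionally on $A_N$. The constant in \eqref{eq-four} does not depend on $A_N$, and
$\sup_N\|A_N\|<\infty$ almost surely. Hence $\cL_{A_N+\delta_NV_N}\to u_{p+q}$ in $L^1_{\rm loc}$
almost surely, and we conclude as before. \qed

\section{The Weyl law}

We prove Theorem \ref{thm-weyl}. Write $b=\{\re p,\im p\}$, and let $d^2z$ be Lebesgue measure on
$\C$. The function $z\mapsto\mathcal J_z(0)$ is the logarithmic potential of $p_*(dx\,d\xi)$, and
$u_p(z)-\mathcal J_z(0)$ has compact support by \eqref{eq-large}. Therefore
\begin{equation}\label{eq-iff}
 \nu_p=p_*(dx\,d\xi)\quad\Longleftrightarrow\quad
 \varphi=0\text{ minimizes }\mathcal J_z\text{ for almost every }z .
\end{equation}

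Let $\varphi\in C^1$. The function $t\mapsto\mathcal J_z(t\varphi)$ is convex, and it is Lipschitz
locally uniformly in $z$. Let $D_z(\varphi)$ be its right derivative at $0$, which vanishes for
$|z|>\sup|p|$. For real $\psi\in C_c^\infty(\C)$,
\[
 \frac1{2\pi}\int\Delta\psi(z)\,\mathcal J_z(t\varphi)\,d^2z
 =\iint\psi\big(p(x,\xi-it\nabla\varphi)\big)\,dx\,d\xi .
\]
Differentiating at $t=0^+$, by dominated convergence, we get
\begin{equation}\label{eq-var}
 \frac1{2\pi}\int\Delta\psi(z)\,D_z(\varphi)\,d^2z
 =2\im\iint(\partial_z\psi)(p)\;\nabla\varphi\cdot\partial_\xi p\;dx\,d\xi .
\end{equation}
The chain rule gives
\[
 \dv_x\big((\partial_z\psi)(p)\,\partial_\xi p\big)
 -\dv_\xi\big((\partial_z\psi)(p)\,\partial_xp\big)
 =(\partial_z\partial_{\bar z}\psi)(p)\,\{p,\bar p\}=-\frac i2\,(\Delta\psi)(p)\,b .
\]
The second divergence has integral zero in $\xi$. So, after an integration by parts in $x$, the
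right-hand side of \eqref{eq-var} becomes $\iint\varphi\,b\,(\Delta\psi)(p)\,dx\,d\xi$. Two compactly
supported distributions with the same Laplacian are equal. Hence
\begin{equation}\label{eq-first}
 \frac1{2\pi}\,D_z(\varphi)\,d^2z=p_*\big(\varphi\,b\;dx\,d\xi\big).
\end{equation}

Suppose that the Weyl law holds. By \eqref{eq-iff}, $D_z(\varphi)\geq0$ and $D_z(-\varphi)\geq0$ for
almost every $z$. So the measure \eqref{eq-first} vanishes for every $\varphi$. The integral in
\eqref{eq-bracket} is continuous in $x$, and therefore it vanishes identically.

Conversely, suppose that \eqref{eq-bracket} holds. By \eqref{eq-first}, for almost every $z$ we have
$D_z(\varphi)=0$ for all $\varphi$ in a countable dense subset of $C^1$. Convexity gives
$\mathcal J_z(\varphi)\geq\mathcal J_z(0)$ for these $\varphi$, and continuity gives it for all
$\varphi$. By \eqref{eq-iff}, the Weyl law holds. \qed

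\end{document}
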